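\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\la}{\lambda}
\newcommand{\1}{\mathbf{1}}
\newcommand{\OL}{O(L^{-\infty})}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[ ]{ON THE FINITE-VOLUME SPECTRUM OF A QUANTUM SYSTEM WITH ANY NUMBER OF PARTICLES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ non relativistic particles in dimension three, with rapidly decreasing, possibly nonlocal, two-body and many-body forces that produce no bound states or zero energy resonances.

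For every $N$ we prove that the energy levels below $E_0$ in a periodic box of side $L$ are determined, up to $\OL$, by the infinite-volume scattering matrices below $E_0$. We also derive an $N$-particle quantization condition of L\"uscher type. The forces need not be small.

The proof shows that interactions with the same scattering matrices are conjugate by unitary operators with short-range generators. It rests on propagation and decay estimates which are uniform down to zero energy.

As an application, the scattering matrices determine all the virial coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Scattering experiments measure the $S$-matrix and not the Hamiltonian. Nevertheless, two basic properties of confined matter are believed to depend on the interaction only through the $S$-matrix: the energy levels of a few particles in a large box, and the virial coefficients of a dilute gas. The first belief underlies the extraction of scattering amplitudes from lattice simulations.

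For two particles it was established by L\"uscher \cite{L}. Up to rapidly decreasing errors, the levels on a torus solve an equation which contains only the phase shifts. For three particles Polejaeva and Rusetsky \cite{PR} showed that the spectrum is again fixed by the $S$-matrix, and explicit quantization conditions were obtained in \cite{HS1}, \cite{HPR}, \cite{MD} (see the review \cite{HS2}). The three-particle derivations rearrange the Faddeev equations or a sum of diagrams, at the level of rigour customary in physics. For four or more particles the general results known to us are perturbative, like the expansions of the ground state energy in \cite{HY}, \cite{BDS}.

The second belief goes back to Beth and Uhlenbeck \cite{BU} for two particles. Dashen, Ma and Bernstein \cite{DMB} extended it formally to all orders, and Buslaev and Merkuriev \cite{BM} treated the third virial coefficient. We know of no proof for the higher ones.

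The obstacles are the same in both problems. Subsystems collide off their energy shell, and the $N$-body amplitude is singular whenever a sequence of collisions is kinematically possible.

Here we settle both questions for every $N$, for systems without bound states or zero energy resonances. We do not analyse the singularities. Instead we compare two Hamiltonians with the same $S$-matrices. Ekstein \cite{E} observed that they are unitarily equivalent, and Polyzou and Gl\"ockle \cite{PG} showed that a change of the two-body force off shell can be traded for a three-body force. An abstract unitary operator cannot be transplanted to a box, however. Our main task is to prove that it can be generated by operators of short range.

\medskip
We now describe the model. The particles have mass $1/2$, and
$X_n=\{x\in\R^{3n}:\sum x_i=0\}$ is the configuration space of $n$ of them in the centre of mass frame. We fix the statistics once for all, so that $\cH_n$ is the symmetric subspace of $L^2(X_n)$, the antisymmetric one, or the whole space. For $C\subset\{1,\dots,n\}$, let $x^C\in X_{|C|}$ be the positions of the particles of $C$ relative to their centre of mass. The Hamiltonian is
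\begin{equation}\label{H}
H_n=-\Delta+\sum_{|C|\ge2}V_C\qquad\text{in }\cH_n ,
\end{equation}
where $V_C$ is a copy of an operator $V_{|C|}$ acting on the variable $x^C$.

To put $N$ particles on the torus $(\R/L\mathbb Z)^3$, fix a smooth radial $\zeta$, equal to $1$ on the unit ball and supported in the ball of radius $2$. Let $\ell=L/(100N)$. Where the particles of $C$ are close together, $x^C$ is well defined, and we set
\begin{equation}\label{HL}
V_{C,L}=\zeta(x^C/\ell)\,V_C\,\zeta(x^C/\ell),\qquad
H_{n,L}=-\Delta+\sum_C V_{C,L}.
\end{equation}
Here $H_{n,L}$ includes the motion of the centre of mass. Summing over periodic images instead would change it by $\OL$ in norm.

\medskip
The results are stated in section 2 and proved in section 3, with the help of estimates which are postponed. Section 4 contains those uniform in the energy, and section 5 those on clusters. In section 6 we turn to the virial expansion.

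\section{Results and notation}

Let $p=-i\nabla$, $A=\frac12(x\cdot p+p\cdot x)$ and $\jb x=(1+x^2)^{1/2}$. We denote by $\cV_n$ the class of operators $B$ in $L^2(X_n)$ such that $\jb x^mB'\jb x^m$ is bounded for every $m$, whenever $B'$ is $B$ or an iterated commutator of $B$ with $A$ and the components of $p$. It contains multiplication by Schwartz functions, and the class $\cS_n$ of operators with Schwartz kernel.

An \emph{interaction} is a family $V=(V_2,\dots,V_N)$ of self-adjoint, permutation invariant operators $V_n\in\cV_n$. For $2\le n\le N$ we assume

\medskip\noindent
(A-1) $H_n\ge-c\Delta$ in $\cH_n$, for some $c>0$;

\smallskip\noindent
(A-2) the wave operators $W_n^\pm=\text{s-}\lim_{t\to\pm\infty}e^{itH_n}e^{it\Delta}$ are unitary in $\cH_n$.

\medskip
These conditions express the absence of bound states and of zero energy resonances. They hold for all small interactions, by the argument of \cite{IO}. They also hold for nonnegative Schwartz pair potentials of any size \cite{FH2}, \cite{SS}.

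Let $S_n=(W_n^+)^*W_n^-$. Objects related to a second interaction $V'$ carry a prime. We say that $V$ and $V'$ \emph{agree below $E_0$ up to $n$ particles} if $S_m=S'_m$ on the spectral subspace $\{-\Delta<E_0\}$ for all $m\le n$.

\begin{theorem}\label{t1}
Let $V,V'$ satisfy {\rm(A-1), (A-2)} and agree below $E_0$ up to $N$ particles. Let $e_1\le e_2\le\dots$ and $e_1'\le e_2'\le\dots$ be the eigenvalues of $H_{N,L}$ and $H'_{N,L}$ in a sector of fixed total momentum. Then for every $E_1<E_0$ and every $m$
\[
|e_j-e_j'|\le c_mL^{-m}\qquad\text{whenever }\min(e_j,e_j')\le E_1 ,
\]
with $c_m$ independent of $j$, of the sector and of the large side $L$.
\end{theorem}

For the quantization condition we regard $V'$ as the true interaction, and $V$ as any model which reproduces the scattering of fewer than $N$ particles. We write $H=H_N$, and $\mathsf H_L$ for $H_{N,L}$ at total momentum zero. The latter acts on a flat torus covered by $X_N$, and we identify the two spaces near the origin. Put
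\[
\zeta_0=\zeta(x/\ell),\qquad \zeta_1=\zeta(4x/\ell),\qquad Y_i=H\zeta_i-\zeta_i\mathsf H_L .
\]
Let $\Gamma(E)u$ be the restriction of the Fourier transform of $(W_N^-)^*u$ to the sphere of energy $E$, normalized by $\Gamma(E)^*\Gamma(E)=\delta(H-E)$. Fix a real Schwartz function $\theta$ with $\int\theta=1$ and $\hat\theta$ supported in $[-1,1]$, and set $\pi_+(a)=\int_{-\infty}^a\theta$, $\pi_-=1-\pi_+$. We define
\begin{equation}\label{F}
F_L(E)=2\pi i\,\Gamma(E)\,\pi_-(A)\,Y_0\,(\mathsf H_L-E)^{-1}\,Y_1^*\,\pi_+(A)\,\Gamma(E)^* .
\end{equation}
This operator acts on the energy shell and depends only on the model. Let $s_{\min}(B)=\|B^{-1}\|^{-1}$, and $s_{\min}(B)=0$ if $B$ is not invertible.

\begin{theorem}\label{t2}
Let $V,V'$ satisfy {\rm(A-1), (A-2)} and agree below $E_0$ up to $N-1$ particles. Put
\[
s_L(E)=s_{\min}\Big(1+\big(1-S_N(E)^*S_N'(E)\big)F_L(E)\Big),\quad
d_L(E)=\dist(E,\spec\mathsf H'_L).
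\]
For every compact $I\subset(0,E_0)$ and $M>0$ there is $\kappa$ such that, for every $m$ and $L\ge L_m$,
\[
s_L(E)\le L^\kappa d_L(E)+L^{-m},\qquad d_L(E)\le L^\kappa s_L(E)+L^{-m}
\]
for almost all $E\in I$ with $\dist(E,\spec\mathsf H_L)\ge L^{-M}$.
\end{theorem}

Thus, away from the poles of $F_L$, the true levels are located up to $\OL$ by the condition that $1+(1-S_N^*S_N')F_L$ be singular. The excluded energies have measure $O(L^{3N-3-M})$. For $N=2$ and $V=0$ the condition has the form of L\"uscher's.

Both theorems follow from a structural result. For $G\in\cS_n$ and $m\ge n$, we write $G^{(m)}=\sum_{|C|=n}G_C$, acting in $\cH_m$.

\begin{theorem}\label{t3}
Let $V,V'$ satisfy {\rm(A-1), (A-2)}. They agree below $E_0$ up to $N$ particles if and only if, for every $E_1<E_0$, there are self-adjoint, permutation invariant $G_n\in\cS_n$ such that
\[
U_n^*\,g(H_n')\,U_n=g(H_n),\qquad U_n=e^{iG_2^{(n)}}\cdots e^{iG_n^{(n)}},
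\]
for $2\le n\le N$ and all $g\in C_0^\infty(-\infty,E_1)$.
\end{theorem}

Some comments are in order. Nonlocal potentials, many-body forces and a finite range of energies are the setting of effective theories. Theorem 1 says that any such theory which reproduces the scattering data also reproduces the levels. The error $\OL$ is natural in our class, since the periodization \eqref{HL} is ambiguous at that order. Systems with bound clusters are not covered.

The main difficulty is the threshold. Propagation estimates localize the unitary equivalence at energy $\la^2$ only within a wavelength $1/\la$. This would leave errors decreasing like a fixed power of $L$. We remove them with a decay estimate of Rellich type which is uniform as $\la\to0$.

\medskip
We shall use the following conventions.

- $a\lesssim b$ means $a\le cb$, with $c$ independent of the scales $\la$, $r$, $L$.

- $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm.

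- Operators in $\cH_n$ are extended by zero when we speak of their kernels. If $B$ and $B^*$ map $L^2$ into the Schwartz space, then $B\in\cS_n$.

- A \emph{symbol} is a function with $|g^{(k)}(E)|\lesssim\jb E^{-1-k}$ for all $k$. Resolvent bounds are transferred to symbols by the Helffer--Sj\"ostrand formula.

- The commutators of $-\Delta$ and the $V_C$ with $p$ are bounded. Hence $g(H_n)$ maps $L^2$ into every Sobolev space if $g$ is a Schwartz function.

- By Hardy's inequality, $\|\jb{x^C}^{-1}u\|\lesssim\|\nabla u\|$. With (A-1) this gives
\begin{equation}\label{equiv}
\|\nabla u\|\lesssim\|H_n^{1/2}u\|\lesssim\|\nabla u\|,\qquad u\in\cH_n .
\end{equation}

\section{Proof of theorems 1, 2, 3}

We shall use three estimates, proved in section 4 for $H=H_n$ under (A-1), (A-2). They are uniform in $\la=2^{-j}$, $j\ge0$. For $m\ge1$, $\chi\in C_0^\infty(0,\infty)$, $K\in\cS_n$ and $s\ge0$,
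\begin{align}
\|\jb{\la x}^m(\la^{-2}H-z)^{-1}\jb{\la x}^{-m}\|&\lesssim\jb z^m|\Im z|^{-m-1},\label{res}\\
\|\jb{\la x}^m\pi_\pm(A)\,e^{\pm isH/\la^2}\chi(H/\la^2)K\|_{HS}&\lesssim\jb s^{-2}.\label{prop}
\end{align}
If $0\le E\lesssim\la^2$, and $w\in D(H)$ and $(H-E)w$ lie in all polynomially weighted $L^2$ spaces, then
\begin{equation}\label{rel}
\|\jb x^mw\|\lesssim\|\jb{\la x}^{12m}w\|+\|\jb x^{m+4}(H-E)w\| .
\end{equation}
From section 5 we need corollary \ref{conn}, on differences of Hamiltonians with the same subsystems, and proposition \ref{conj}, on conjugation by $e^{iG^{(m)}}$.

\medskip\noindent
3.a \emph{Short range of the relative wave operator}

\medskip
Fix $n$ and $E_*$, and write $H=H_n$, $H'=H_n'$. We suppose that $S_n=S_n'$ below $E_*$ and that
\begin{equation}\label{ind}
g(H_m)=g(H_m')\qquad\text{for all }m<n,\quad g\in C_0^\infty(-\infty,E_*).
\end{equation}
By corollary \ref{conn},
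\begin{equation}\label{diff}
g(H')-g(H)\in\cS_n\qquad\text{for }g\in C_0^\infty(-\infty,E_*).
\end{equation}
The unitary operators $W_n'^\pm(W_n^\pm)^*$ are the strong limits of $e^{itH'}e^{-itH}$. They coincide on $\{H<E_*\}$ because the scattering operators do. Call their common value $\Omega$. We claim that
\begin{equation}\label{claim}
(\Omega-1)g(H)\in\cS_n\qquad\text{for }g\in C_0^\infty(-\infty,E_*).
\end{equation}

Take $h\in C_0^\infty(-\infty,E_*)$ with $h=1$ on the support of $g$, and put
\[
J=h(H')h(H),\qquad K=H'J-JH .
\]
Applying \eqref{diff} to $h$ and to $Eh(E)$ gives $K\in\cS_n$. With a dyadic partition of unity we write $g=\sum_{j\ge0}g_j$ on $(0,\infty)$. Here $g_j(E)=f_j(E/\la^2)$ with $\la=2^{-j}$, and the $f_j$ are bounded in $C^\infty$ and supported in a fixed compact subset of $(0,\infty)$. Let $\chi\in C_0^\infty(0,\infty)$ equal $1$ there, and set
\[
B_j=(\Omega-h(H'))\,g_j(H),\qquad \chi'=\chi(H'/\la^2).
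\]

\emph{Decay beyond the wavelength.} Duhamel's formula gives two expressions for the same operator:
\[
\chi'B_j=i\int_0^{\pm\infty}e^{itH'}\chi'K\,e^{-itH}g_j(H)\,dt .
\]
We multiply the one with the sign $\pm$ by $\pi_\pm(A)$, add the two, and use \eqref{prop}. This yields $\|\jb{\la x}^m\chi'B_j\|_{HS}\lesssim\la^{-2}$.

Since $\Omega g_j(H)=g_j(H')\Omega$ and $(1-\chi')g_j(H')=0$, we have
\[
(1-\chi')B_j=(1-\chi')\big(g_j(H')J-Jg_j(H)\big).
\]
Moreover $(H'-z)^{-1}J-J(H-z)^{-1}=-(H'-z)^{-1}K(H-z)^{-1}$. Hence \eqref{res} gives the same bound for this part, and
\begin{equation}\label{far}
\|\jb{\la x}^mB_j\|_{HS}\lesssim\la^{-2}\qquad\text{for every }m.
\end{equation}

\emph{Decay at unit scale.} We have $H'B_j-B_jH=-Kg_j(H)$. Represent $H$ as multiplication by $E(\omega)$ on a measure space. A Hilbert--Schmidt operator is then a square integrable $\cH_n$-valued function of $\omega$. The functions $w$ and $f$ corresponding to $B_j$ and $-Kg_j(H)$ satisfy
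\[
(H'-E(\omega))\,w(\omega)=f(\omega),
\]
and they vanish unless $0<E(\omega)\lesssim\la^2$. We square \eqref{rel} and integrate in $\omega$. By \eqref{far},
\begin{equation}\label{near}
\|\jb x^mB_j\|\lesssim\la^{-2}\qquad\text{for every }m.
\end{equation}

The loss in \eqref{near} does not depend on $m$, so interpolation removes it. By \eqref{equiv} for both Hamiltonians, $\|\nabla\Omega g_j(H)\|\lesssim\la$ and
\[
\|\nabla h(H')g_j(H)\|\lesssim\|H'^{1/2}g_j(H)\|\lesssim\|H^{1/2}g_j(H)\|\lesssim\la .
\]
Hardy's inequality gives $\|\jb x^{-1}B_j\|\lesssim\la$. Therefore
\[
\|\jb x^mB_j\|\le\|\jb x^{-1}B_j\|^{3/4}\,\|\jb x^{4m+3}B_j\|^{1/4}\lesssim\la^{1/4},
\]
which is summable in $j$.

Now $(\Omega-1)g(H)=\sum_jB_j+(h(H')-h(H))g(H)$, so this operator maps $L^2$ into all weighted spaces. It equals $g(H')\Omega-g(H)$, so it also maps into all Sobolev spaces. Its adjoint is $(\Omega^*-1)g(H')+g(H')-g(H)$. This has the same properties, by \eqref{diff} and the symmetry between $H$ and $H'$. Thus \eqref{claim} is proved.

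\medskip\noindent
3.b \emph{Proof of theorem 3}

\medskip
We keep the assumptions of 3.a and take $E_1<E_*$. Let $P$, $P'$ be the spectral projections of $H$, $H'$ on $[0,E_1]$. Choose a real $\psi$ with $1-\psi\in C_0^\infty(-\infty,E_*)$ and $\psi=0$ on $[0,E_1]$, and define
\[
Z=\Omega\,(1-\psi(H)^2)+\psi(H')\psi(H).
\]
By \eqref{diff} and \eqref{claim}, $Z-1\in\cS_n$. Moreover $ZP=P'Z=\Omega P$.

The operator $Z$ is Fredholm of index zero. The spaces $\ker Z$ and $\ker Z^*$ consist of Schwartz functions, orthogonal to the ranges of $P$ and $P'$ respectively. Add to $Z$ an isometry of $\ker Z$ onto $\ker Z^*$. It can be chosen to commute with permutations, since the index vanishes on each isotypic component. We obtain an invertible $Z_1\in1+\cS_n$ with $Z_1P=P'Z_1=\Omega P$. Then $U=Z_1(Z_1^*Z_1)^{-1/2}$ is unitary and $UP=P'U=\Omega P$.

If $B\in\cS_n$ is normal and $\varphi$ is holomorphic near its spectrum, with $\varphi(0)=0$, then $\varphi(B)=\varphi'(0)B+B\varphi_1(B)B\in\cS_n$, with $\varphi_1$ bounded. Hence $U-1\in\cS_n$. The spectrum of $U$ accumulates only at $1$, so we can take a logarithm: $U=e^{iG_n}$ with $G_n=G_n^*\in\cS_n$. By construction
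\[
e^{-iG_n}g(H')e^{iG_n}=g(H)\qquad\text{for }g\in C_0^\infty(-\infty,E_1).
\]

We now replace $V'$ by its conjugate under $G_n$ (proposition \ref{conj}). This preserves (A-1), (A-2), all the scattering operators, and $H_m'$ for $m<n$. So \eqref{ind} holds with $n+1$ and $E_1$ in place of $n$ and $E_*$. For $n=2$ condition \eqref{ind} is empty. Induction on $n$, with an arbitrarily small loss of energy at each step, proves the existence of $G_2,\dots,G_N$.

Conversely, suppose that the $G_n$ exist. The wave operators of $U_n^*H_n'U_n$ and of $H_n$ then coincide on $\{-\Delta<E_1\}$. By proposition \ref{conj}, $S_n=S_n'$ there. \hfill$\Box$

\medskip\noindent
3.c \emph{Proof of theorem 1}

\medskip
Take $E_1<E_2<E_0$. By proposition \ref{conj}, conjugation moves the eigenvalues in each sector by $\OL$. So, by theorem 3, we may assume that $g(H_n)=g(H_n')$ for all $n\le N$ and $g\in C_0^\infty(-\infty,E_2)$.

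Let $-b$ be a common lower bound of the Hamiltonians on the torus. Choose
\begin{equation}\label{h}
\begin{gathered}
h\in C_0^\infty(-\infty,E_2),\quad h\text{ nondecreasing on }[-b,\infty),\\
\text{with slope }1\text{ near }[-b,E_1].
\end{gathered}
\end{equation}
Corollary \ref{conn} gives $h(H_{N,L})-h(H'_{N,L})=\OL$. By the min-max principle in each sector, $|h(e_j)-h(e_j')|=\OL$ uniformly in $j$. This is the assertion. \hfill$\Box$

\medskip\noindent
3.d \emph{Proof of theorem 2}

\medskip
Take $\max I<E_1<E_2<E_0$ and $h$ as in \eqref{h}. By theorem 3 we may assume \eqref{ind} with $n=N$ and $E_*=E_2$. Corollary \ref{conn} then gives
\[
K:=h(H')-h(H)\in\cS_N,\qquad h(\mathsf H_L')=h(\mathsf H_L)+\zeta_0K\zeta_0+\OL .
\]
Write $K=k\sigma k$ with $k=|K|^{1/2}$ and $\sigma=\sigma^*=\sigma^{-1}$. Then $k\in\cS_N$: indeed $\|Dk\|^2=\|D|K|D^*\|<\infty$ for every differential operator $D$ with polynomial coefficients. Put
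\begin{gather*}
r^\pm=(H-E\mp i0)^{-1},\qquad r_L=(\mathsf H_L-E)^{-1},\\
R=(h(H)-h(E)-i0)^{-1},\qquad R_L=(h(\mathsf H_L)-h(E))^{-1},\\
\Lambda=\sigma+kRk,\qquad \Lambda_L=\sigma+k\zeta_0R_L\zeta_0k .
\end{gather*}
The norms of $r_L$ and $R_L$ are $O(L^M)$. We write $a\approx a'$ if each of the two is bounded by $L^\kappa$ times the other plus $\OL$.

Let $\tilde R_L$ be the resolvent of $h(\mathsf H_L)+\zeta_0K\zeta_0$ at $h(E)$. The identities
\[
\tilde R_L=R_L-R_L\zeta_0k\Lambda_L^{-1}k\zeta_0R_L,\qquad
\Lambda_L^{-1}=\sigma-\sigma k\zeta_0\tilde R_L\zeta_0k\sigma
\]
show that $d_L(E)\approx s_{\min}(\Lambda_L)$. In the same way $\Lambda^{-1}=\sigma-\sigma kR'k\sigma$. Both $\Lambda$ and $\Lambda^{-1}$ are bounded uniformly on $I$, by proposition \ref{p42}.

The pair $h(H'),h(H)$ has the same wave operators as $H',H$ below $E_1$. In the representation given by $\Gamma=\Gamma(E)$, its scattering matrix is $S_N^*S_N'$. The stationary formula for trace class perturbations (\cite{Y}, chapter 7) therefore reads
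\begin{equation}\label{stat}
1-S_N(E)^*S_N'(E)=2\pi i\,\Gamma k\Lambda^{-1}k\Gamma^*\qquad\text{for a.e. }E .
\end{equation}

It remains to compute $\Lambda_L-\Lambda$. We have $R=r^++q(H)$ and $R_L=r_L+q(\mathsf H_L)$, where $q$ is a constant plus a symbol. By proposition \ref{loc}, the contributions of $q$ cancel up to $\OL$. So
\[
\Lambda_L-\Lambda=k(\zeta_0r_L\zeta_1-r^+\zeta_1)k+\OL .
\]
The definition of $Y_i$ gives $\zeta_0r_L=r^+\zeta_0+r^+Y_0r_L$ and $r_L\zeta_1=\zeta_1r^++r_LY_1^*r^+$. By \eqref{offdiag}, $Y_0\zeta_1$ and $\1_{|x|\le\ell/8}Y_i$ are $\OL$. Hence
\[
\Lambda_L-\Lambda=k\,r^+\,Y_0r_LY_1^*\,r^+k+\OL .
\]
By proposition \ref{p42}, the operators $\pi_\mp(A)r^\pm k$ map into all weighted spaces. They give $\OL$ when multiplied by $Y_i^*$. Since $r^+-r^-=2\pi i\,\Gamma^*\Gamma$, we can replace $r^+k$ by $2\pi i\,\pi_+(A)\Gamma^*\Gamma k$, and $kr^+$ by $2\pi i\,k\Gamma^*\Gamma\pi_-(A)$. Therefore
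\[
\Lambda^{-1}\Lambda_L=1+T_1T_2+\OL,\qquad T_1=2\pi i\,\Lambda^{-1}k\Gamma^*F_L,\quad T_2=\Gamma k .
\]
Both factors are polynomially bounded in $L$. From $(1+T_1T_2)^{-1}=1-T_1(1+T_2T_1)^{-1}T_2$ and the symmetric identity, we get $s_{\min}(\Lambda_L)\approx s_{\min}(1+T_2T_1)$. By \eqref{stat}, the right hand side is $s_L(E)$. \hfill$\Box$

\section{Estimates uniform down to zero energy}

Throughout this section $H=H_n$, and (A-1), (A-2) are assumed. The commutator of $H$ with $A$ is
\begin{equation}\label{comm}
i[H,A]=2H+\sum_C\tilde V_C,\qquad \tilde V_C=i[V_C,A]-2V_C\in\cV_{|C|}.
\end{equation}
The first result controls the last sum. Part (i) uses the stability of invertibility in a scale of spaces, an idea due to \v Sne\u\i berg \cite{Sn}. Part (ii) follows the induction of Froese and Herbst \cite{FH1}.

\begin{prop}\label{p41}
{\rm(i)} There is $\delta>0$ such that $\|\jb{x^C}^{-2}\1_{[0,\epsilon]}(H)\|\lesssim\epsilon^{1/2+\delta}$.

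{\rm(ii)} $\|\jb{x^C}^{-1}\1_{[E-\epsilon,E+\epsilon]}(H)\|\to0$ as $\epsilon\to0$, uniformly for $E$ in compact sets.
\end{prop}

\begin{proof}
(i) Hardy's inequality in three of the variables $x^C$ shows that $\jb{x^C}^{-2}|p|^{-s}$ is bounded for $0\le s<3/2$. So
\[
T(z)=1+|p|^{-1+2z}\sum_CV_C\,|p|^{-1-2z}
\]
is bounded and analytic in $\cH_n$ for $|\Re z|<1/4$. By (A-1), $T(0)$ is invertible, and hence so is $T(\delta)$ for a small $\delta>0$. For $u$ with compact spectral support in $(0,\infty)$,
\[
\|\jb{x^C}^{-2}u\|\lesssim\||p|^{1+2\delta}u\|\lesssim\||p|^{-1+2\delta}Hu\|\lesssim\|H^{1/2+\delta}u\| .
\]
The last step uses $H\lesssim-\Delta$ and the operator monotonicity of the power $1-2\delta$. Such $u$ are dense.

(ii) We use induction on $n$. By compactness it suffices to treat a fixed $E$. Given $\eta>0$, take $f\in C_0^\infty$ with $0\le f\le1$ and $f=1$ near $E$. By the induction hypothesis, its support can be chosen so small that $\|\jb{x^C}^{-1}f(H_a)\|\le\eta$ for every proper partition $a$ having $C$ inside a cluster (see section 5 for the notation).

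Cover $\{|x|\ge\rho\}$, dyadic shell by dyadic shell, with proper cells. Their doubles have bounded overlap. On a cell of size $r$ whose type separates $C$, we have $\jb{x^C}^{-1}\lesssim1/r$. Proposition \ref{loc} then gives
\[
\|\1_{|x|\ge\rho}\jb{x^C}^{-1}f(H)\|\lesssim\eta+\rho^{-1}.
\]
The operator $\1_{|x|\le\rho}f(H)$ is compact, and $H$ has no eigenvalues by (A-2). So its product with $\1_{[E-\epsilon,E+\epsilon]}(H)$ tends to zero in norm.
\end{proof}

\begin{prop}\label{p42}
The estimates \eqref{res} and \eqref{prop} hold. Moreover, let $r^\pm=(H-E\mp i0)^{-1}$ and $K\in\cS_n$. For some $m_0$ and every $m$, the operators
\[
\jb x^{-m_0}r^\pm\jb x^{-m_0},\qquad\jb x^m\pi_\mp(A)r^\pm K
\]
are bounded uniformly for $E$ in compact subsets of $(0,\infty)$.
\end{prop}

\begin{proof}
Put $\varrho=\jb{\la x}$, $H_\la=\la^{-2}H$ and $R=(H_\la-z)^{-1}$. By \eqref{wcomm}, Hardy's inequality and \eqref{equiv}, the operator $(H_\la+1)^{-1/2}[H_\la,\varrho^m]\varrho^{1-m}$ is bounded uniformly in $\la$. Then \eqref{res} follows by induction from $\varrho^mR=R\varrho^m+R[H_\la,\varrho^m]R$.

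We now use the minimal velocity estimate of Hunziker, Sigal and Soffer (\cite{HSS}, theorem 1.1). Let $\mathbf H$, $\mathbf A$ be self-adjoint, and suppose that all iterated commutators of $\mathbf A$ with $f(\mathbf H)$, $f\in C_0^\infty$, are bounded. Suppose also that
\[
\1_{\mathcal I}(\mathbf H)\,i[\mathbf H,\mathbf A]\,\1_{\mathcal I}(\mathbf H)\ge c\,\1_{\mathcal I}(\mathbf H)
\]
on an open interval $\mathcal I$. Then for $\chi\in C_0^\infty(\mathcal I)$ and $0<c'<c$, uniformly in $a\in\R$,
\[
\|\1_{\mathbf A<a+c's}\,e^{-is\mathbf H}\chi(\mathbf H)\,\1_{\mathbf A\ge a}\|=O(s^{-\infty}),\qquad s\to+\infty .
\]

To obtain constants independent of $\la$, we apply this to the direct sum of the $H_\la$ over all small dyadic $\la$, with $\mathbf A$ the direct sum of copies of $A$. The iterated commutators of $H$ with $A$ are form bounded by $H$, because of \eqref{equiv}. This gives the first hypothesis. The second holds on any interval with compact closure in $(0,\infty)$: by proposition \ref{p41}(i), the sum in \eqref{comm} contributes $O(\la^{4\delta})$ to $i[H_\la,A]$. For the finitely many remaining $\la$ we split $\chi$ into pieces with small support and use proposition \ref{p41}(ii).

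Taking $a=-c's/2$, and then reversing the signs of $\mathbf H$ and $\mathbf A$, we find for every $M$
\begin{equation}\label{minv}
\|\1_{\pm A>-c's/2}\,e^{\pm isH_\la}\chi(H_\la)\jb A^{-M}\|\lesssim\jb s^{-M},\qquad s\ge0 .
\end{equation}
Hence, without the weight, the left hand side of \eqref{prop} is $O(\jb s^{-\infty})$.

In the variable $\log|x|$, the operator $\pi_\pm(A)$ is an $L^2$-bounded convolution with a distribution supported in $[-1,1]$. So $\varrho^m\pi_\pm(A)\varrho^{-m}$ is bounded uniformly in $\la$. Together with \eqref{res}, this shows that with the weight $\varrho^{2m}$ the left hand side of \eqref{prop} grows at most polynomially in $s$. The Cauchy--Schwarz inequality gives \eqref{prop}.

For the last assertions take $\la=1$ and $\chi=1$ near the energies considered. The function $(1-\chi(t))/(t-E)$ is a symbol, so the corresponding operator preserves the weighted spaces. The rest of $r^\pm$ is $\pm i\int_0^\infty e^{\mp is(H-E)}\chi(H)\,ds$. We estimate it by \eqref{minv} and \eqref{prop}, noting that $\jb A^M\chi(H)\jb x^{-2M}$ is bounded.
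\end{proof}

The last result improves decay at the scale of the wavelength to decay at unit scale.

\begin{prop}
The estimate \eqref{rel} holds.
\end{prop}

\begin{proof}
Let $f=(H-E)w$. We proceed in three steps.

\emph{Step 1: the potential terms.} For $s\ge1$ and $\varrho=\jb x^s$,
\[
(\varrho w,H\varrho w)=\Re(\varrho^2w,Hw)-\tfrac12(w,[\varrho,[\varrho,H]]w).
\]
By (A-1) and \eqref{wcomm}, $\|\nabla(\varrho w)\|\lesssim\|\jb x^{s-1}\jb{\la x}w\|+\|\jb x^{s+1}f\|$. Hardy's inequality then gives
\begin{equation}\label{cacc}
\|\jb x^s\jb{x^C}^2V_Cw\|\lesssim\|\jb x^{s-1}\jb{\la x}w\|+\|\jb x^{s+1}f\| .
\end{equation}

\emph{Step 2: a Carleman inequality} (compare \cite{Ho}, section 14.7). Let $u$ be rapidly decreasing in $H^2$ and vanish for $|x|\le1$. We claim that, uniformly in $E\ge0$,
\begin{equation}\label{carl}
\||x|^{s-1/8}u\|\lesssim\||x|^{s+2}(\Delta+E)u\| .
\end{equation}
Put $\nu=\dim X_n$, $|x|=e^t$, $\tau=s+1$ and $v=|x|^{s+\nu/2}u$. The right hand side is the norm of $\mathcal Pv-2\tau\partial_tv$ on the cylinder $\R\times S^{\nu-1}$, where
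\[
\mathcal P=\partial_t^2+\tau^2+\Delta_{S^{\nu-1}}-(\nu-2)^2/4+Ee^{2t}.
\]
An integration by parts gives
\[
\|\mathcal Pv-2\tau\partial_tv\|^2=\|\mathcal Pv\|^2+4\tau^2\|\partial_tv\|^2+4\tau E\|e^tv\|^2 .
\]
Since $v=0$ for $t\le0$, we have $\|v(t)\|^2\le t\|\partial_tv\|^2$. Thus $\|e^{-t/8}v\|\lesssim\|\partial_tv\|$, which proves \eqref{carl}.

\emph{Step 3: a parametrix.} The potential terms are too large to be inserted directly in \eqref{carl}. We exploit the fact that they are concentrated near subspaces of codimension at least three. Let $\1_k$ be the indicator of $\{2^k\le\jb x<2^{k+1}\}$, $k\ge0$, and set
\[
w_k=-(-\Delta+4^{-k})^{-1}\1_k\sum_CV_Cw,\qquad
a_k=2^{k/2}\sum_C\|\1_k\jb{x^C}^2V_Cw\| .
\]
In $L^2(\R^3)$, the Hilbert--Schmidt norm of $(-\Delta+\mu^2)^{-1}\jb y^{-2}$ is $c\mu^{-1/2}$. Using this in three of the variables $x^C$, we get $\|w_k\|\lesssim a_k$. The kernel $\mathcal G_\mu$ of $(-\Delta+\mu^2)^{-1}$ is positive and satisfies $\jb{\mu x}^s\mathcal G_\mu\lesssim\mathcal G_{\mu/2}$. So the same argument gives
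\[
\|\jb x^sw_k\|\lesssim2^{ks}a_k,\qquad s\ge0 .
\]

The function $\tilde w=w-\sum w_k$ solves $(-\Delta-E)\tilde w=f+\sum(4^{-k}+E)w_k$. We apply \eqref{carl} with $s=m+1/8$ to $(1-\zeta)\tilde w$, and bound the commutator with $\zeta$ by elliptic regularity. The result is
\[
\|\jb x^mw\|\lesssim\|w\|+\|\jb x^{m+3}f\|+\sum_k2^{k(m+1/8)}(1+\la^24^k)\,a_k .
\]
We estimate the sum by \eqref{cacc} with $s=m+3/4$ and $s=m+11/4$, and obtain
\[
\|\jb x^mw\|\lesssim\|\jb x^{m-1/4}\jb{\la x}^3w\|+\|\jb x^{m+4}f\| .
\]
Finally, $\jb x^{m-1/4}\jb{\la x}^3\le\eta\jb x^m+c_\eta\jb{\la x}^{12m}$ for every $\eta>0$. For small $\eta$ the first term is absorbed by the left hand side.
\end{proof}

\section{Some cluster estimates}

An operator $B_C$, with $B\in\cV_{|C|}$, commutes with the function obtained from any weight by setting $x^C=0$. The difference between $\varrho^s$, for $\varrho=\jb{\la x}$ and $\la\le1$, and that function is $O(\la\varrho^{s-1})$ times a power of $\jb{x^C}$. Such powers are absorbed by $B_C$. Hence, for all $s$ and $m$,
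\begin{equation}\label{wcomm}
\begin{aligned}
\|\jb{x^C}^m[\varrho^s,B_C]\varrho^{1-s}\jb{x^C}^m\|&\lesssim\la,\\
\|\varrho^{1-s}[\varrho^s,[\varrho^s,B_C]]\varrho^{1-s}\|&\lesssim\la^2 .
\end{aligned}
\end{equation}
Similarly, if $\phi$ is a smooth cutoff at scale $r$, and $Q$, $Q'$ are sets at distance at least $r$,
\begin{equation}\label{offdiag}
\|[\phi,B_C]\|\lesssim r^{-1},\qquad\|\1_QB_C\1_{Q'}\|=O(r^{-\infty}).
\end{equation}
If $C\cap D\ne\emptyset$, then $\jb{x^{C\cup D}}\lesssim\jb{x^C}\jb{x^D}$. Commuting these weights as above and using Leibniz's rule, we find
\begin{equation}\label{prod}
B_C\,B'_D\in\cV_{|C\cup D|}\qquad\text{for }B\in\cV_{|C|},\ B'\in\cV_{|D|}.
\end{equation}

Let $a$ be a partition of the particles into clusters. It is \emph{proper} if it has at least two clusters. We denote by $H_a$ the Euclidean Hamiltonian in which only the $V_C$ with $C$ inside a cluster are kept.

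A \emph{cell} of type $a$ and size $r\ge1$ is a ball $Q$ of radius $r$ in configuration space. At its centre, particles of the same cluster coincide and different clusters are at least $10r$ apart. On the torus we require that $r/L$ be small, and we identify $3Q$ with a Euclidean ball. The centre of mass may be removed or not. We denote by $\phi_Q$ a radial cutoff, equal to $1$ on $\frac32Q$ and supported in $2Q$.

By compactness and scaling, a large shell $\{\rho\le|x|\le2\rho\}$ of $X_n$ is covered by a bounded number of proper cells of size comparable to $\rho$. In the same way, the torus is covered by a bounded number of cells of size comparable to $L$.

\begin{prop}\label{loc}
Let $H$ be the Hamiltonian \eqref{H} or \eqref{HL}, with no restriction of statistics. If $Q$ is a cell of type $a$ and size $r$, and $g$ is a symbol, then for every $m$
\[
\|\1_Q\big(g(H)-g(H_a)\phi_Q\big)\|\lesssim r^{-m}.
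\]
If $g$ is a Schwartz function, the same holds in trace norm. The constants depend on finitely many seminorms of $g$.
\end{prop}

\begin{proof}
Let $R$, $R_a$ be the resolvents of $H$, $H_a$ at $z$. Take cutoffs $\phi_0,\dots,\phi_{m+1}$ at scale $r$, supported in $\frac43Q$, each equal to $1$ in an $O(r)$ neighbourhood of the support of the previous one, with $\phi_0=1$ on $Q$. We iterate
\[
\phi_iR_a=R_a\phi_i+R_a[H_a,\phi_i]R_a
\]
and use \eqref{offdiag}. Each commutator gains a factor $r^{-1}\jb z/|\Im z|$, so
\[
\|\phi_0R_a(1-\phi_{m+1})\|\lesssim r^{-m}\jb z^{m+1}|\Im z|^{-m-2}.
\]
Next,
\[
\phi_0(R_a\phi_Q-R)=\phi_0R_a(\phi_QH-H_a\phi_Q)R .
\]
The terms $V_C$ which link different clusters are $O(r^{-\infty})$ on $2Q$. Hence the middle factor is an operator of first order whose product with $\phi_{m+1}$ is $O(r^{-\infty})$. This proves the bound in operator norm.

If $g$ is a Schwartz function, $T=\phi_0(g(H)-g(H_a)\phi_Q)$ maps $L^2$ boundedly into every Sobolev space over $2Q$. Its singular values therefore satisfy $s_i\lesssim(r^{3n}/i)^4$. We conclude from $\sum s_i\le\|T\|^{1/2}\sum s_i^{1/2}$.
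\end{proof}

\begin{cor}\label{conn}
Assume {\rm(A-1)} and \eqref{ind}, and let $g\in C_0^\infty(-\infty,E_*)$. Then $K=g(H_n')-g(H_n)$ belongs to $\cS_n$. At total momentum zero,
\[
g(H'_{n,L})-g(H_{n,L})=\zeta_0K\zeta_0+\OL .
\]
If \eqref{ind} holds also for $m=n$, then $g(H'_{n,L})-g(H_{n,L})=\OL$ in all sectors.
\end{cor}

\begin{proof}
The operator $H_a$ is a sum of commuting nonnegative operators: the Hamiltonians of the clusters and a kinetic energy. So \eqref{ind} implies $g(H_a)=g(H_a')$ for proper $a$, on functions with the prescribed symmetry inside each cluster. If $u\in\cH_n$ and $Q$ has type $a$, then $\phi_Qu$ is such a function.

By proposition \ref{loc}, $\1_{|x|\ge\rho}K=O(\rho^{-\infty})$. Since $K$ is self-adjoint and smoothing, $K\in\cS_n$. The statements on the torus follow by covering it with cells. At total momentum zero, the only cell which is not proper is centred at the origin, and there the difference is $K$ up to $\OL$.
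\end{proof}

\begin{prop}\label{conj}
Let $V$ be an interaction, and let $G\in\cS_n$ be self-adjoint and permutation invariant. There is an interaction $\hat V$ such that $\hat H_m=H_m$ for $m<n$, and
\[
\hat H_m=e^{-iG^{(m)}}H_m\,e^{iG^{(m)}}\qquad\text{for }m\ge n .
\]
If $V$ satisfies {\rm(A-1), (A-2)}, so does $\hat V$, and $\hat S_m=S_m$ for all $m$. Moreover $\hat H_{m,L}$ is unitarily equivalent to $H_{m,L}+\OL$ in each sector of total momentum.
\end{prop}

\begin{proof}
Put $G_D=0$ for $|D|\ne n$, and consider the linear system
\[
\partial_sV_C(s)=i[-\Delta,G_C]+i\sum_{\substack{C'\cup D=C\\ C'\cap D\ne\emptyset}}[V_{C'}(s),G_D],\qquad V(0)=V .
\]
By \eqref{prod} it is triangular in $|C|$. Multiplication by $G_D$, $D\subset C$, is bounded in the Banach space defined by the seminorms of $\cV_{|C|}$ up to any given order. So the system has a unique solution, which is an interaction. Operators on disjoint sets of particles commute, hence $\partial_sH_m(s)=i[H_m(s),G^{(m)}]$. We take $\hat V=V(1)$.

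Since $G^{(m)}e^{it\Delta}\to0$ strongly as $t\to\pm\infty$, we have $\hat W_m^\pm=e^{-iG^{(m)}}W_m^\pm$. This gives (A-2) and $\hat S_m=S_m$. Applying the first part to $V=0$ and $-G$, together with Hardy's inequality, gives $e^{iG^{(m)}}(-\Delta)e^{-iG^{(m)}}\lesssim-\Delta$. Hence (A-1) is preserved.

Define $G_L$ on the torus as in \eqref{HL}. If $C'\cap D\neq\emptyset$, the product $V_{C',L}G_{D,L}$ changes by $\OL$ when all its factors are cut off to configurations where $C'\cup D$ has diameter at most $\epsilon L$. For small $\epsilon$ it then coincides with the Euclidean product. The commutator with $\Delta$ is treated in the same way. Therefore
\[
\partial_sH_{m,L}(s)=i[H_{m,L}(s),G_L]+\OL
\]
in operator norm. We integrate this equation, and note that $e^{iG_L}$ commutes with translations and permutations.
\end{proof}

\section{Application to the virial expansion}

Let $Z_{n,L}=\Tr e^{-\beta H_{n,L}}$, divided by $n!$ if no symmetry is imposed. The cluster coefficients are defined by the formal series
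\[
\log\Big(1+\sum_{n\ge1}z^nZ_{n,L}\Big)=L^3\sum_{n\ge1}z^nb_{n,L}(\beta).
\]
The $n$-th virial coefficient is a rational function of the limits $b_1,\dots,b_n$ as $L\to\infty$.

\begin{cor}
Let $V,V'$ satisfy {\rm(A-1), (A-2)}, and suppose that $S_n=S_n'$ for $n\le N$. Then $b_n(\beta)=b_n'(\beta)$ for all $n\le N$ and $\beta>0$.
\end{cor}

\begin{proof}
For a partition $a$ with $k$ clusters, let $\mu(a)=(-1)^{k-1}(k-1)!$. Let $\mathfrak S_a$ be the group of permutations preserving each cluster, and let $H_{a,L}$ be the analogue of $H_a$ on the torus. Let $\varepsilon(\tau)$ be $1$, the sign of $\tau$, or the indicator of the identity, according to the statistics. Put
\[
\xi_L(g)=\frac1{n!\,L^3}\sum_a\mu(a)\sum_{\tau\in\mathfrak S_a}\varepsilon(\tau)\Tr\big(g(H_{a,L})\,\tau\big).
\]
Then $b_{n,L}(\beta)=\xi_L(g)$, for a Schwartz function $g$ equal to $e^{-\beta E}$ above the common lower bound of the operators.

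For $g\in C_0^\infty$, the inner sum is a constant times a sum of polynomially many terms $g(e_{j_1}+\dots+e_{j_k})$, where the $e_{j_i}$ are eigenvalues of the clusters. By theorem 1, $\xi_L(g)-\xi'_L(g)\to0$. It remains to bound $\xi_L(g)$ by a Schwartz seminorm of $g$, uniformly in $L$.

We split the trace according to the diameter of the configuration. Bounded diameters contribute $O(L^3)$ to the trace. The configurations of diameter comparable to a large $\rho\lesssim L$ are covered by $O(L^3)$ proper cells of size comparable to $\rho$. Consider the trace over a subset of one such cell, of type $a_0$. By proposition \ref{loc}, we may replace $H_{a,L}$ by $H_{a\wedge a_0}$ with an error $O(\rho^{-\infty})$, where $a\wedge a_0$ is the common refinement.

After this replacement the permutations outside $\mathfrak S_{a_0}$ contribute nothing, since they move the cell away from its double. So the inner sum depends only on $a\wedge a_0$. For every refinement $a_1$ of $a_0$, the sum of $\mu(a)$ over all $a$ coarser than $a_1$ vanishes, because $a_1$ is proper. M\"obius inversion gives
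\[
\sum_{a:\ a\wedge a_0=a_1}\mu(a)=0 .
\]
Thus the main terms cancel, and the diameters comparable to $\rho$ contribute $O(\rho^{-\infty})$ to $\xi_L(g)$. Summing over dyadic $\rho$ gives the uniform bound.

The contribution of bounded diameters converges as $L\to\infty$, again by proposition \ref{loc}. So the limits $b_n$ and $b_n'$ exist, and they are equal by the density of $C_0^\infty$ in the Schwartz space.
\end{proof}

This proves, to all orders, the principle of \cite{DMB} that the equation of state of a dilute gas depends only on scattering data. We do not prove the explicit trace formula proposed there, which requires a regularization of the forward singularities of $S_n$.

\end{document}
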